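\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Mf}{\mathcal M_{\rm f}}
\newcommand{\ve}{\varepsilon}
\newcommand{\1}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Weak existence and non-existence for mutually catalytic branching in dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the martingale problem for mutually catalytic branching on $\R^d$, with diffusion constant $\sigma^2$ and branching rate $\gamma$, has no solution with both types present if $d\ge3$, or if $d=2$ and $\gamma>16\sigma^2$. No moment condition is imposed. Since planar solutions are known to exist for small $\gamma$, the planar model has a phase transition. As for affine Volterra equations with $L^1$-kernels, we take the cumulative variance as the unknown and test it against shifted kernels. Combined with stability and duality arguments, this approach also gives existence in the plane for $\gamma\le2.04\,\sigma^2$ and uniqueness in a moment class for $\gamma\le1.21\,\sigma^2$. It further shows that the branching rate seen in scaling limits of the lattice model saturates. We conclude with an application to hyper-rough Volterra equations.
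\\[2ex]
\noindent\textbf{Keywords:} Mutually catalytic branching, collision local time, self-duality, phase transition, stochastic Volterra equations.
\\[2ex]
\noindent\textbf{MSC2020 Classification:} 60J68, 60H15, 60K35, 60H20
\end{abstract}

\section{Introduction}

This paper deals with the solvability of the system
\begin{equation}\label{eq:spde}
\partial_t X^j_t(x)=\frac{\sigma^2}2\Delta X^j_t(x)+\sqrt{\gamma X^1_t(x)X^2_t(x)}\;\dot W^j_t(x),\qquad j=1,2,
\end{equation}
where $\sigma,\gamma>0$ and $\dot W^1,\dot W^2$ are independent white noises on $\R_+\times\R^d$. It describes two diffusing populations, each of which branches at a rate proportional to the local density of the other. For $d\geq2$ the heat kernel is not locally square integrable in space-time. The unknowns are then measures, and their product is read as a collision local time. We show that, in this sense, \eqref{eq:spde} cannot be solved when $d\ge3$, nor when $d=2$ and $\gamma>16\sigma^2$. The question and the method come from two different lines of work.

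$\bullet$ \textit{From the lattice to the plane.} \citet{DP98} introduced \eqref{eq:spde} on $\Z^d$ and on $\R$, and uniqueness follows from the self-duality of \citet{M98}. Although planar super-Brownian motion is singular, \citet{D02a,D02b} were able to construct the model on $\R^2$ as a scaling limit of the lattice system. Their construction rests on fourth moments and requires $\gamma/\sigma^2$ to lie below a small explicit constant. \citet{D03} proved uniqueness under an integrability condition, again for small $\gamma/\sigma^2$. To our knowledge these are still the best results. It has remained open whether the restriction on $\gamma$ is only an artefact of the moment method, and whether the model exists in any dimension $d\ge3$.

$\bullet$ \textit{From Volterra equations to branching clocks.} In mild form, \eqref{eq:spde} is a stochastic Volterra equation whose kernel is integrable but not square integrable. \citet{AJ21} solved scalar affine equations of this type by giving up the spot variance. The unknown becomes the cumulative variance, a clock that need not have a density. It is studied through forward processes, which only involve shifted kernels and are therefore ordinary It\^o integrals. Existence then comes from stability and uniqueness from duality. See \citet{AAS26} and \citet{Z26} for recent developments.

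We transfer this point of view to \eqref{eq:spde}, which is not affine. At first we retain only that the two populations are nonnegative and are driven by orthogonal noises with a \emph{common} clock $\Lambda(dt,dx)$. For an exponential functional with exponents $(\psi_1,\psi_2)$, the quadratic term that would produce a Riccati equation is $\psi_1^2+\psi_2^2$. It vanishes when $\psi_2=i\psi_1$. Hence, if $U$ and $V$ are the forward densities of the two types at a space-time point, every holomorphic function of $U+iV$ is a local martingale, whatever the clock. The function $w^2\log w$ shows that the expected variance accumulated before $(U,V)$ reaches size $R$ is at most about $\frac4\pi U_0V_0\log R$. In the plane, a time $r$ before the target, the forward densities are at most of order $1/r$. On the other hand \eqref{eq:spde} calls for a variance close to $\frac{\gamma}{4\pi\sigma^2}U_0V_0\log\frac1r$. These two facts are incompatible when $\gamma>16\sigma^2$.

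Several ingredients are borrowed. The representation of $(U,V)$ as a time-changed Brownian motion in a quadrant goes back to \citet{DP98} and \citet{D02a}. Moments of the corresponding exit law are central in \citet{BDE11} and \citet{KM12}. Martingale problems with an unspecified clock were used in dimension one by \citet{BHO16}. Our comparison of a logarithmic moment with a dimension resembles the degeneracy criterion of \citet{K85} for multiplicative chaos. The duality function is that of \citet{M98}, and our third moment estimate follows the pattern of the moment equations in \citet{D02a}. \vspace{0.4em}

\textbf{Notations} $\Mf$ is the space of finite measures on $\R^d$ with the weak topology, and $\langle\mu,f\rangle=\int f\,d\mu$. We write $C_c^+$ for the nonnegative continuous functions with compact support. The heat kernel is $p_t(x)=(2\pi\sigma^2t)^{-d/2}e^{-|x|^2/(2\sigma^2t)}$ and $S_t$ is convolution with $p_t$. For $X=(X^1,X^2)$ we set $a=X^1+X^2$, $b=X^1-X^2$ and $|X|=a(\R^d)$. The constant $C$ may change from line to line. \vspace{0.4em}

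\textbf{Outline} The results are stated in Section~\ref{S:main}, and the estimates on which they rest are collected in Section~\ref{S:apriori}. Non-existence is proved in Section~\ref{S:non} and existence in Section~\ref{S:ex}. Section~\ref{S:dual} contains the duality arguments. Section~\ref{S:volterra} returns to Volterra equations.

\section{Main results}\label{S:main}

We first fix the notion of solution. On a filtered probability space, let $X=(X^1,X^2)$ be a continuous adapted $\Mf^2$-valued process with deterministic initial value. Let $\Lambda$ be a random measure on $\R_+\times\R^d$ such that $\Lambda_t=\Lambda([0,t]\times\cdot)$ is a continuous adapted $\Mf$-valued process with $\Lambda_0=0$. We call $X$ a \emph{pair with clock $\Lambda$} if, for $\varphi,\psi\in C_c^\infty$,
\begin{equation}\label{eq:mp}
M^j_t(\varphi)=\langle X^j_t,\varphi\rangle-\langle X^j_0,\varphi\rangle-\int_0^t\Big\langle X^j_s,\frac{\sigma^2}2\Delta\varphi\Big\rangle ds,\qquad j=1,2,
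\end{equation}
are local martingales with
\begin{equation}\label{eq:bracket}
[M^j(\varphi),M^k(\psi)]_t=\1_{j=k}\,\langle\Lambda_t,\varphi\psi\rangle .
\end{equation}
Extending $M^j$ to a martingale measure as in \citet{W86} gives the mild form
\begin{equation}\label{eq:mild}
\langle X^j_s,S_{t-s}\varphi\rangle=\langle X^j_0,S_t\varphi\rangle+\int_0^s\!\!\int S_{t-r}\varphi(y)\,M^j(dr,dy),\qquad s\le t,\quad\varphi\in C_b^2 .
\end{equation}
In particular the forward densities $s\mapsto S_{t-s}X^j_s(x)$, $s<t$, are orthogonal nonnegative local martingales. Their product is denoted by
\[
z_s(t,x)=S_{t-s}X^1_s(x)\,S_{t-s}X^2_s(x),\qquad s<t .
\]
We call $X$ a \emph{solution} of \eqref{eq:spde} if it is a pair with clock $\Lambda=\gamma L$, where $L$ is the collision local time of $X$. This means that, for all $t\geq0$ and $\varphi\in C_c^+$,
\begin{equation}\label{eq:clt}
L^\delta_t(\varphi):=\frac1\delta\int_0^t\!\int_s^{s+\delta}\!\!\int\varphi(x)z_s(r,x)\,dx\,dr\,ds\longrightarrow\langle L_t,\varphi\rangle
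\end{equation}
in probability as $\delta\downarrow0$. This is the martingale problem of \citet{D02a}, except that we ask only for local martingales.

\subsection{A bound on the clock and non-existence}

Our first theorem holds for every clock, and in particular does not use \eqref{eq:clt}.

\begin{theorem}\label{T:clock}
Let $X$ be a pair with clock $\Lambda$. If $d\ge3$, then $\Lambda=0$ almost surely. If $d=2$, then for every $s\ge0$ and every lower semicontinuous $\chi\geq0$ on $(s,\infty)\times\R^2$,
\begin{equation}\label{eq:speed}
\E\Big[\int\chi\,d\Lambda\,\Big|\,\Fc_s\Big]\le16\sigma^2\int_s^\infty\!\!\int\chi(t,x)z_s(t,x)\,dx\,dt .
\end{equation}
\end{theorem}

\begin{theorem}\label{T:non}
Assume that $d\ge3$, or that $d=2$ and $\gamma>16\sigma^2$. Then \eqref{eq:spde} has no solution with $X^1_0\neq0$ and $X^2_0\ne0$.
\end{theorem}

\begin{proof}
Both theorems are proved in Section~\ref{S:non}.
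\end{proof}

If one type is absent, the heat flow is a solution. So the condition on $X_0$ cannot be weakened.

\subsection{Existence and uniqueness in the plane}

Solutions are constructed from the model of \citet{DP98} on $\ve\Z^d$, $\ve\in(0,1]$:
\begin{equation}\label{eq:lattice}
dX^{j}_t(x)=\frac{\sigma^2}2\Delta_\ve X^{j}_t(x)\,dt+\sqrt{\gamma\ve^{-d}X^{1}_t(x)X^{2}_t(x)}\,dW^j_t(x),\qquad j=1,2 .
\end{equation}
Here $\Delta_\ve f(x)=\ve^{-2}\sum_{|e|=1}(f(x+\ve e)-f(x))$ and the $W^j(x)$ are independent Brownian motions. The initial value is always the restriction to $\ve\Z^d$ of a fixed pair $X_0\in(C_c^+)^2$. By \citet{DP98}, \eqref{eq:lattice} has a nonnegative solution with finite total mass, unique in law. We denote it by $X^\ve$.

On the lattice, $\int f\,dx$ means $\ve^d\sum_xf(x)$, and functions are identified with measures accordingly. The symbols $p_t$, $S_t$ and $z_s$ then refer to the generator $\frac{\sigma^2}2\Delta_\ve$. With these conventions \eqref{eq:mp}--\eqref{eq:mild} hold with $\Delta_\ve$ in place of $\Delta$ and with the clock $\Lambda^\ve=\gamma X^1_t(x)X^2_t(x)\,dx\,dt$. Moreover,
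\begin{equation}\label{eq:bessel}
p_t(x)\le p_t(0)=\ve^{-d}\big(e^{-\tau}I_0(\tau)\big)^d,\qquad\tau=\sigma^2t/\ve^2,
\end{equation}
where $I_0$ is the modified Bessel function. The function $e^{-\tau}I_0(\tau)$ is decreasing and behaves like $(2\pi\tau)^{-1/2}$ at infinity. Set
\[
c_0=\sup_{\tau>0}\tau\big(e^{-\tau}I_0(\tau)\big)^2,\qquad\gamma_\beta=\frac{2^\beta\sin(\pi\beta)}{\pi c_0}\,\sigma^2,\qquad0<\beta\le\tfrac12 .
\]
One has $\sqrt{c_0}=0.4688\ldots$, see \citet{BCV16}. Hence $\gamma_{1/2}>2.04\,\sigma^2$ and $\gamma_{1/4}>1.21\,\sigma^2$.

A solution on $\R^2$ is called \emph{$\beta$-regular} if, for all $s\ge0$ and $T>0$,
\begin{gather}
\E[L(dt,dx)\,|\,\Fc_s]=z_s(t,x)\,dx\,dt\quad\text{on }(s,\infty)\times\R^2,\label{eq:R1}\\
\sup\big\{r^\beta\,\E\big[(S_ra_t(y))^3\big]:t\le T,\ r\in(0,1],\ y\in\R^2\big\}<\infty.\label{eq:R2}
\end{gather}

\begin{theorem}\label{T:ex}
Let $d=2$ and $X_0\in(C_c^+)^2$.
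\begin{enumerate}
\item[(i)] If $\gamma<\gamma_\beta$ for some $\beta<1/2$, then $X^\ve$ is tight in $C(\R_+,\Mf^2)$ as $\ve\to0$, and every limit point is a $\beta$-regular solution. In particular \eqref{eq:spde} has a solution whenever $\gamma<\gamma_{1/2}$.
\item[(ii)] If $\gamma<\gamma_{1/4}$, then all solutions started at $X_0$ that are $\beta$-regular for some $\beta<1/4$ have the same law, and $X^\ve$ converges to this law.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{S:ex} for (i) and Section~\ref{S:uniq} for (ii).
\end{proof}

\subsection{Scaling limits at large branching rates}

The lattice model exists for all $\gamma$ and $d$. The next theorem describes its behaviour beyond the range of Theorem~\ref{T:ex}. Fix $t>0$ and nonzero $X_0^1,X_0^2,\varphi\in C_c^+$. Let $Y^\ve_\gamma=\langle a_t,\varphi\rangle$, computed from \eqref{eq:lattice}. With the semigroup of $\R^d$, set
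\[
y_0=\langle a_0,S_t\varphi\rangle,\qquad B=\int_0^t\!\!\int z_0(s,y)\big(S_{t-s}\varphi(y)\big)^2dy\,ds>0 .
\]
The lattice analogues $y_0^\ve$ and $B_\ve$ converge to $y_0$ and $B$. By \eqref{eq:mild}, $Y^\ve_\gamma$ has mean $y_0^\ve$ and variance $2\gamma B_\ve$.

\begin{theorem}\label{T:lattice}
\begin{enumerate}
\item[(i)] If $d\ge3$, then $Y^\ve_{\gamma(\ve)}\to y_0$ in probability for every choice of rates $\gamma(\ve)>0$.
\item[(ii)] If $d=2$, every sequence $\ve\to0$ has a subsequence along which $Y^\ve_\gamma$ converges in law, for all $\gamma>0$, to some $Y_\gamma$. The effective rate $g(\gamma)=\operatorname{Var}(Y_\gamma)/(2B)$ satisfies $g(\gamma)=\gamma$ for $\gamma\le\gamma_{1/2}$, and
\[
0\le g(\gamma)-g(\tilde\gamma)\le\gamma-\tilde\gamma,\qquad g(\gamma)\le16\sigma^2,\qquad\text{for all }\gamma\geq\tilde\gamma>0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{S:comp}.
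\end{proof}

Thus the planar limit is random for every $\gamma$. Moreover there is $\gamma_c\in[\gamma_{1/2},16\sigma^2]$ such that $g(\gamma)=\gamma$ for $\gamma\le\gamma_c$, while $\gamma_c\le g(\gamma)<\gamma$ for $\gamma>\gamma_c$.

\begin{remark}
We do not determine $\gamma_c$, nor do we show that it is independent of the data and of the subsequence. The solvability of \eqref{eq:spde} in the plane is left open for $\gamma_{1/2}\le\gamma\le16\sigma^2$.
\end{remark}

\section{A-priori estimates}\label{S:apriori}

We begin with a bound on the mean exit time of planar Brownian motion from a quarter disc, written in martingale form. The constant $4/\pi$ is what matters.

\begin{lemma}\label{L:quadrant}
Let $U,V$ be nonnegative continuous local martingales with $[U]=[V]=A$, $A_0=0$ and $[U,V]=0$. If $U+V\le R$ for a constant $R>0$, then
\[
\E[A_\infty\,|\,\Fc_0]\le\frac4\pi\,U_0V_0\log(eR)+U_0+V_0 .
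\]
\end{lemma}

\begin{proof}
Write $w=u+iv=\rho e^{i\theta}$ with $\theta\in[0,\pi/2]$, and set
\[
G(u,v)=\frac\theta2(u^2-v^2)+\frac\pi4v^2,\qquad F(u,v)=\frac4\pi\Big(uv\log\frac{eR}\rho-G(u,v)\Big).
\]
The functions $uv$ and $uv\log\rho+\frac\theta2(u^2-v^2)=\frac12\Im(w^2\log w)$ are harmonic. Hence $\Delta F=-2$ in the open quadrant. With $\alpha=\frac\pi2-2\theta\in[-\frac\pi2,\frac\pi2]$,
\[
G=\frac{\rho^2}4\Big(\frac\pi2-\alpha\sin\alpha\Big),\qquad uv=\frac{\rho^2}2\cos\alpha .
\]
The even function $\alpha\sin\alpha+2\cos\alpha$ decreases on $[0,\frac\pi2]$ to the value $\frac\pi2$. Therefore $0\le G\le uv$. Since also $uv\log(1/\rho)\le\rho/(2e)$, we obtain for $\rho\le R$
\begin{equation}\label{eq:Fbound}
0\le F(u,v)\le\frac4\pi\,uv\log(eR)+u+v .
\end{equation}
Let $\tau_n$ be the first time at which $U\wedge V\le1/n$. By It\^o's formula, $F(U,V)+A$ stopped at $\tau_n$ is a nonnegative local martingale. So $\E[A_{\tau_n}|\Fc_0]\le F(U_0,V_0)$. A nonnegative local martingale is absorbed at zero, so that $A$ is constant once $U\wedge V$ has vanished. Thus $A_{\tau_n}\uparrow A_\infty$, and \eqref{eq:Fbound} gives the claim.
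\end{proof}

Next we apply this bound to the forward densities. In the following lemma $X_0$ may be random.

\begin{lemma}\label{L:master}
Let $X$ be a pair with clock $\Lambda$. Let $m,r>0$, let $\tau=\inf\{s:|X_s|\ge m\}$, and let $\Gamma\in\Fc_0$ be contained in $\{|X_0|<m\}$. For every measurable $\chi\ge0$,
\begin{multline}\label{eq:master}
\E\Big[\1_\Gamma\int_{[0,\tau]\times\R^d}\Big(\int_r^\infty\!\!\int p_h(x)^2\chi(s+h,y+x)\,dx\,dh\Big)\Lambda(ds,dy)\Big]\\
\le\E\Big[\1_\Gamma\int_r^\infty\!\!\int\chi(t,x)\Big(\frac4\pi\log\big(em\,p_r(0)\big)z_0(t,x)+S_ta_0(x)\Big)dx\,dt\Big].
\end{multline}
The same holds for $(X^\ve,\Lambda^\ve)$, and in that case $r=0$ is allowed.
\end{lemma}

\begin{proof}
Fix $t>r$ and $x$. Let $U,V$ be the processes $\1_\Gamma S_{t-s}X^j_s(x)$, $j=1,2$, stopped at $s=(t-r)\wedge\tau$. Then $U+V\le m\,p_r(0)$. By \eqref{eq:mild}, Lemma~\ref{L:quadrant} applies with
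\[
A_\infty=\1_\Gamma\int_{[0,(t-r)\wedge\tau]\times\R^d}p_{t-s}(x-y)^2\,\Lambda(ds,dy).
\]
Take expectations, multiply by $\chi(t,x)$ and integrate over $(t,x)$. On the lattice $p_0(0)=\ve^{-d}$ is finite, so the argument also covers $r=0$.
\end{proof}

The last estimate is needed only for the positive results. On a fixed lattice, $|X^\ve|$ is a local martingale whose bracket grows at rate at most $\gamma\ve^{-d}|X^\ve|^2$. Hence $\sup_{t\le T}|X^\ve_t|$ has moments of all orders, and the local martingales in our lattice computations are true martingales.

\begin{lemma}\label{L:third}
Let $d=2$, $\beta\in(0,\frac12]$, $\gamma<\gamma_\beta$ and $T\ge1$. There is a constant $C$, independent of $\ve$, such that $X^\ve$ satisfies
\[
\E\big[(S_ra_t(y))^3\big]\le Cr^{-\beta},\qquad t\le T,\quad r\in(0,1],\quad y\in\ve\Z^2 .
\]
\end{lemma}

\begin{proof}
Define
\[
J_t(x)=\sup_y\E\big[X^1_t(y)X^2_t(y)a_t(y+x)\big],\qquad\vartheta_t(r)=\int p_r(x)J_t(x)\,dx .
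\]
For $j=1,2$, apply It\^o's formula to the product of the three martingales $S_{t-s}X^1_s(y)$, $S_{t-s}X^2_s(y)$ and $S_{t-s}X^j_s(y+x)$. Only the two factors of type $j$ have a nonzero covariation. Summing over $j$ and writing $h=t-s$, we get
\[
J_t(x)\le\|a_0\|_\infty^3+\gamma\int_0^t\!\!\iint p_h(w)\,p_h(x-w)\,p_h(w')\,J_{t-h}(w'-w)\,dw\,dw'\,dh .
\]
Integration against $p_r(x)$ turns $p_h(x-w)$ into $p_{h+r}(w)$, which is at most $c_0/(\sigma^2(h+r))$ by \eqref{eq:bessel}. Therefore
\[
\vartheta_t(r)\le\|a_0\|_\infty^3+\frac{\gamma c_0}{\sigma^2}\int_0^t\frac{\vartheta_{t-h}(2h)}{h+r}\,dh .
\]
The number $N=\sup\{r^\beta\vartheta_t(r):t\le T,\ 0<r\le4T\}$ is finite for fixed $\ve$. From
\[
\int_0^\infty\frac{(2h)^{-\beta}}{h+r}\,dh=\frac{\pi\,r^{-\beta}}{2^\beta\sin(\pi\beta)}
\]
we obtain $N\le(4T)^\beta\|a_0\|_\infty^3+(\gamma/\gamma_\beta)N$. So $N$ is bounded uniformly in $\ve$. Finally, It\^o's formula for the cube of $s\mapsto S_{t+r-s}a_s(y)$ gives
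\[
\E\big[(S_ra_t(y))^3\big]\le\|a_0\|_\infty^3+6\gamma\int_r^{r+t}p_h(0)\,\vartheta_{t+r-h}(2h)\,dh\le C+CN\int_r^\infty h^{-1-\beta}dh .\qedhere
\]
\end{proof}

\section{Non-existence}\label{S:non}

\begin{proof}[Proof of Theorem~\ref{T:clock}]
After a time shift we may take $s=0$, with $X_0$ random. By monotone convergence it is enough to treat a continuous $\chi\geq0$ with compact support in $(0,\infty)\times\R^d$. Set
\[
I(r)=\int_r^1p_{2h}(0)\,dh=\int_r^1(4\pi\sigma^2h)^{-d/2}dh .
\]
Since $d\ge2$, $I(r)\to\infty$ as $r\downarrow0$. The identity $p_h(x)^2=p_{2h}(0)p_{h/2}(x)$ then shows that, for every $(s,y)$,
\[
\frac1{I(r)}\int_r^\infty\!\!\int p_h(x)^2\chi(s+h,y+x)\,dx\,dh\longrightarrow\chi(s,y).
\]
Moreover, for every $m$,
\[
\frac4\pi\,\frac{\log(em\,p_r(0))}{I(r)}\longrightarrow\kappa_d:=
\begin{cases}16\sigma^2,&d=2,\\0,&d\ge3.\end{cases}
\]
On $\{|X_0|<m\}$, the functions $z_0(t,x)$ and $S_ta_0(x)$ are bounded by a constant on the support of $\chi$. Divide \eqref{eq:master} by $I(r)$ and apply Fatou's lemma on the left:
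\[
\E\Big[\1_\Gamma\int_{[0,\tau]\times\R^d}\chi\,d\Lambda\Big]\le\kappa_d\,\E\Big[\1_\Gamma\iint\chi\,z_0\,dx\,dt\Big].
\]
The right-hand side does not depend on $m$. Since $X$ is continuous, $\tau\to\infty$ as $m\to\infty$, so we may remove the stopping. The resulting inequality holds for all $\Gamma\in\Fc_0$ on which $|X_0|$ is bounded. This proves \eqref{eq:speed} if $d=2$, and $\Lambda=0$ if $d\geq3$.
\end{proof}

Convergence in probability in \eqref{eq:clt} does not determine the mean of $L$, so we cannot compare expectations. We turn \eqref{eq:speed} into a pathwise inequality instead, by means of the approximate Laplacians of \citet{M66}. We include the short proof.

\begin{lemma}\label{L:meyer}
Let $A$ be a continuous, adapted, non-decreasing process with $A_0=0$ and $\E[A_t]<\infty$ for all $t$. Then, as $\delta\downarrow0$,
\[
A^\delta_t:=\frac1\delta\int_0^t\E[A_{s+\delta}-A_s\,|\,\Fc_s]\,ds\longrightarrow A_t\quad\text{in }L^1 .
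\]
\end{lemma}

\begin{proof}
Suppose first that $A$ is bounded. Put $D_s=A_{s+\delta}-A_s$. Then $\delta^{-1}\int_0^tD_s\,ds$ is at most $A_{t+\delta}$ and converges to $A_t$. The variables $D_s-\E[D_s|\Fc_s]$ are orthogonal at times at least $\delta$ apart. Hence
\[
\E\Big[\Big(A^\delta_t-\frac1\delta\int_0^tD_s\,ds\Big)^2\Big]\le\frac2\delta\int_0^t\E[D_s^2]\,ds\le2\,\E\Big[A_{t+\delta}\sup_{s\le t}D_s\Big]\longrightarrow0 .
\]
In general write $A=A\wedge n+(A-n)^+$. For $\delta\le1$, the second term contributes at most $\E[(A_{t+1}-n)^+]$ to the $L^1$-norm of either side. This tends to zero as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:non}]
Let $X$ be a solution. We claim that $L=0$. For $d\ge3$ this is Theorem~\ref{T:clock}. For $d=2$, fix $\varphi\in C_c^+$ and $n\geq1$, and set $A_t=(\gamma\langle L_t,\varphi\rangle)\wedge n$. The increments of $A$ are at most those of $\langle\Lambda_\cdot,\varphi\rangle$. So \eqref{eq:speed}, applied with $\chi(r,x)=\1_{(s,s+\delta)}(r)\varphi(x)$, gives
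\[
A^\delta_t\le16\sigma^2L^\delta_t(\varphi).
\]
Both sides converge in probability, by Lemma~\ref{L:meyer} and \eqref{eq:clt}. Letting $\delta\downarrow0$ and then $n\to\infty$, we find $\gamma\langle L_t,\varphi\rangle\le16\sigma^2\langle L_t,\varphi\rangle$. Since $\gamma>16\sigma^2$, the claim follows.

By \eqref{eq:mild}, $X$ is then the heat flow started at $X_0$, and $z_s(r,x)=z_0(r,x)$. If both initial measures are nonzero, this function is strictly positive. For $\varphi\neq0$ and $\delta\le t/2$ we get
\[
L^\delta_t(\varphi)\ge\int_{t/2}^t\!\int\varphi(x)z_0(r,x)\,dx\,dr>0 .
\]
This contradicts \eqref{eq:clt} with $L=0$.
\end{proof}

\section{Tightness and existence}\label{S:ex}

\begin{proof}[Proof of Theorem~\ref{T:ex}(i)]
\textit{Step 1. Increments of the clock.} Fix $\varphi\in C_c^+$ and $T>0$. We show that, uniformly in $\ve$,
\begin{equation}\label{eq:kolm}
\E\big[\langle\Lambda^\ve_{s+h}-\Lambda^\ve_s,\varphi\rangle^{3/2}\big]\le Ch^{3/2-\beta},\qquad s\le T,\quad h\le1 .
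\end{equation}
If $h\le\ve^2$, use $a_r(y)\le CS_{\ve^2}a_r(y)$. Jensen's inequality and Lemma~\ref{L:third} then bound the left-hand side by $Ch^{3/2}\ve^{-2\beta}\le Ch^{3/2-\beta}$.

Let now $h>\ve^2$. Over $[s,s+h]$, the martingale $r\mapsto S_{s+2h-r}a_r(y)$ has bracket
\[
Q(y)=2\int_{(s,s+h]\times\R^2}p_{s+2h-r}(y-w)^2\,\Lambda^\ve(dr,dw).
\]
The inequalities of Burkholder--Davis--Gundy and Doob, together with Lemma~\ref{L:third}, give
\begin{equation}\label{eq:Q}
\E[Q(y)^{3/2}]\le C\,\E\big[(S_ha_{s+h}(y))^3\big]\le Ch^{-\beta}.
\end{equation}
For $k\in[h,2h]$, half of the mass of $p_k$ lies in a ball of radius $C\sqrt h$, whose lattice volume is at most $Ch$. By the Cauchy--Schwarz inequality there is thus a fixed ball $D$ with $\int_Dp_k(y-w)^2dy\ge1/(Ch)$ for all $w$ in the support of $\varphi$. Hence $\langle\Lambda^\ve_{s+h}-\Lambda^\ve_s,\varphi\rangle\le Ch\int_DQ(y)\,dy$, and \eqref{eq:kolm} follows from \eqref{eq:Q}.

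\textit{Step 2. Tightness.} Since $3/2-\beta>1$, Kolmogorov's criterion shows that $\langle\Lambda^\ve_\cdot,\varphi\rangle$ is tight in $C(\R_+,\R)$. For $\varphi\in C_c^\infty$, the martingales in \eqref{eq:mp} are Brownian motions run with these clocks, so they are tight as well. The drifts are Lipschitz on $[0,T]$ with constant $C\sup_{t\leq T}|X^\ve_t|$, which is tight by Doob's inequality.

It remains to control the mass at infinity. Let $\psi_R=\psi(\cdot/R)$, where $\psi\geq0$ is smooth, vanishes near $0$ and equals $1$ outside the unit ball. For large $R$, the process $\langle a_t,\psi_R\rangle+CR^{-2}\int_0^t|X^\ve_s|\,ds$ is a nonnegative submartingale whose mean at time $T$ is $O(R^{-2})$. Moreover,
\[
\E\langle\Lambda^\ve_T,\psi_R\rangle\le\gamma\|a_0\|_\infty\int_0^T\E\langle a_t,\psi_R\rangle\,dt=O(R^{-2}).
\]
By Jakubowski's criterion \citep[Theorem II.4.1]{P02}, $(X^\ve,\Lambda^\ve)$ is tight in $C(\R_+,\Mf^3)$.

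\textit{Step 3. Identification of the limit.} Let $(X,\Lambda)$ be a limit point, with its natural filtration. On the lattice, the martingales $M^j(\varphi)$ and $M^j(\varphi)M^k(\psi)-\1_{j=k}\langle\Lambda^\ve_\cdot,\varphi\psi\rangle$ are bounded in $L^{3/2}$ at each time, uniformly in $\ve$, by \eqref{eq:kolm}. The martingale property therefore passes to the limit, and $X$ is a pair with clock $\Lambda$.

On the lattice, orthogonality of the forward densities gives
\[
\E\big[\langle\Lambda^\ve_{t_2}-\Lambda^\ve_{t_1},\varphi\rangle\,\big|\,\Fc_s\big]=\gamma\int_{t_1}^{t_2}\!\!\int\varphi(x)z_s(t,x)\,dx\,dt,\qquad s<t_1<t_2 .
\]
The increment on the left is bounded in $L^{3/2}$, and hence so is the right-hand side. By the local central limit theorem, the right-hand side converges jointly with $(X^\ve,\Lambda^\ve)$ to its continuum analogue. Multiply by a bounded continuous functional of the paths up to time $s$ and pass to the limit. This shows that $L=\Lambda/\gamma$ satisfies \eqref{eq:R1}. Consequently $L^\delta_t(\varphi)=A^\delta_t$ for $A=\langle L_\cdot,\varphi\rangle$, and \eqref{eq:clt} follows from Lemma~\ref{L:meyer}. Finally, \eqref{eq:R2} follows from Lemma~\ref{L:third} and Fatou's lemma.
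\end{proof}

\section{Duality, weak uniqueness and saturation}\label{S:dual}

For a pair of measures $X$ and a pair of nonnegative functions $\tilde X$, the exponent of \citet{M98} is
\[
\zeta(X,\tilde X)=\langle a,\tilde a\rangle-i\langle b,\tilde b\rangle,\qquad\Re\zeta\ge0 .
\]
As shown there, the functions $e^{-\zeta(\cdot,\tilde X)}$, $\tilde X\in(C_c^+)^2$, determine the law of a random pair. If $X$ has clock $\Lambda$, the noises driving $a$ and $b$ are orthogonal and each has clock $2\Lambda$. Since $\tilde a^2-\tilde b^2=4\tilde X^1\tilde X^2$, the It\^o correction for a holomorphic function $\Psi(\zeta)$ is
\begin{equation}\label{eq:ito}
4\,\Psi''(\zeta)\int\tilde X^1(y)\tilde X^2(y)\,\Lambda(dt,dy).
\end{equation}

\subsection{Weak uniqueness}\label{S:uniq}

Two measure-valued solutions cannot be paired directly. Following the regularization in \citet{AJ21}, we separate them by a shifted kernel and then let the shift vanish.

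\begin{proof}[Proof of Theorem~\ref{T:ex}(ii)]
Let $X$ be a $\beta$-regular solution with $\beta<1/4$. By part (i), after increasing $\beta<1/4$ if necessary, there is an independent $\beta$-regular solution $\tilde X$ started at any given $\tilde X_0\in(C_c^+)^2$. Fix $0\le s_0<t$ and $\Gamma\in\Fc_{s_0}$. For $s\ge s_0$ and $s'\geq0$ with $s+s'<t$, set
\[
H(s,s')=\exp\big(-\zeta(X_s,S_{t-s-s'}\tilde X_{s'})\big),\qquad f(s,s')=\E[\1_\Gamma H(s,s')].
\]
The exponent is symmetric in $X_s$ and $\tilde X_{s'}$, and $|H|\le1$. Fix $\kappa\in(0,1)$ and suppose that $t-s-s'=(1+\kappa)\delta$, with $\delta\le1/4$. By \eqref{eq:mild} and \eqref{eq:ito},
\begin{equation}\label{eq:step}
f(s+\delta,s')-f(s,s')=4\gamma\,\E\Big[\1_\Gamma\int_{(s,s+\delta]\times\R^2}H(r,s')\,\tilde z_{s'}(t-r,y)\,L(dr,dy)\Big].
\end{equation}

\textit{Step 1. Replacing $H(r,s')$ by $H(s,s')$ in \eqref{eq:step} causes an error $o(\delta)$, uniformly in $s$.} In this step constants may depend on $\kappa$. Let
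\[
\omega=\sup_{s\le r\le s+\delta}|H(r,s')-H(s,s')|\le2 .
\]
By \eqref{eq:mild}, \eqref{eq:R1} and the boundedness of $\tilde z_0$, we have $\E[(S_h\tilde a_{s'}(y))^2]\le C\log(2/h)$ for $h\le1$. In \eqref{eq:step} the smoothing time $h=t-r-s'$ lies in $[\kappa\delta,2\delta]$. The map $\zeta\mapsto e^{-\zeta}$ is $1$-Lipschitz on $\{\Re\zeta\ge0\}$, so Doob's inequality gives
\[
\E[\omega^3]\le2\,\E[\omega^2]\le C\,\E\int_{(s,s+\delta]\times\R^2}\big(S_{t-r-s'}\tilde a_{s'}(y)\big)^2L(dr,dy)\le C\delta\log(1/\delta).
\]
Fix $R\geq1$ and cover $\{|y|\le R\}$ by at most $CR^2/\delta$ squares $D$ of side $\sqrt\delta$, with centres $y_D$. Comparing Gaussian densities, we have $\tilde z_{s'}(t-r,y)\le C(S_{4\delta}\tilde a_{s'}(y_D))^2$ for $y\in D$. By \eqref{eq:R2}, this bound has $L^{3/2}$-norm at most $C\delta^{-2\beta/3}$. Also $L((s,s+\delta]\times D)\le C\delta^2Q(y_D)$, where $Q$ is the continuum version of the bracket in \eqref{eq:Q}, with $h=\delta$. By \eqref{eq:R2}, the estimate \eqref{eq:Q} holds for it as well. Independence and Minkowski's inequality yield
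\[
\Big\|\int_{(s,s+\delta]\times\{|y|\le R\}}\tilde z_{s'}(t-r,y)\,L(dr,dy)\Big\|_{3/2}\le CR^2\delta^{1-4\beta/3}.
\]
We use H\"older's inequality on $\{|y|\le R\}$ and $\omega\le2$ on the complement. The error is then at most
\[
CR^2\delta^{4(1-\beta)/3}\log^{1/3}(1/\delta)+C\delta\sup_{r\le t}\int_{|y|>R}z_0(r,y)\,dy .
\]
Since $\beta<1/4$, the first term is $o(\delta)$. The supremum tends to $0$ as $R\to\infty$, which completes the step.

\textit{Step 2. Cancellation.} By Step 1 and \eqref{eq:R1}, the increment \eqref{eq:step} equals
\begin{equation}\label{eq:frozen}
4\gamma\,\E\Big[\1_\Gamma H(s,s')\int_J\!\int z_s(r,y)\,\tilde z_{s'}(t-r,y)\,dy\,dr\Big]+o(\delta)
\end{equation}
with $J=(s,s+\delta)$. Exchanging the roles of $X$ and $\tilde X$, the increment $f(s,s'+\delta)-f(s,s')$ equals \eqref{eq:frozen} with $J=(s+\kappa\delta,s+(1+\kappa)\delta)$. The symmetric difference of the two intervals has length $2\kappa\delta$. The inner integral has mean at most $\int z_0(r,y)\tilde z_0(t-r,y)\,dy$, which is bounded in $r$. Hence
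\[
|f(s+\delta,s')-f(s,s'+\delta)|\le C_1\kappa\delta+o(\delta),
\]
where $C_1$ does not depend on $\kappa$. Take $\delta=(t-s_0)/(n+\kappa)$ and sum over the points $(s,s')=(s_0+k\delta,(n-1-k)\delta)$, $0\le k<n$. The sum telescopes, and
\[
\limsup_{n\to\infty}|f(s_0+n\delta,0)-f(s_0,n\delta)|\le C_1\kappa t .
\]

\textit{Step 3. Conclusion.} By continuity, $f(s_0+n\delta,0)\to\E[\1_\Gamma e^{-\zeta(X_t,\tilde X_0)}]$. Also $f(s_0,n\delta)=\E[\1_\Gamma\Phi_{n,\kappa}(X_{s_0})]$, where the bounded function $\Phi_{n,\kappa}$ is defined from the law of $\tilde X$ alone. Letting $\kappa\downarrow0$, we see that the joint law of $(\1_\Gamma,X_{s_0})$ determines that of $(\1_\Gamma,X_t)$. Induction on the number of times shows that the finite-dimensional distributions of $X$ are unique. The convergence of $X^\ve$ now follows from part (i).
\end{proof}

\subsection{Comparison of branching rates}\label{S:comp}

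Running the duality between two \emph{different} rates gives a comparison result in the spirit of \citet{CFG96}.

\begin{lemma}\label{L:comp}
Fix $\ve$ and $\gamma,\tilde\gamma>0$. There is a measure $\nu\geq0$ on $\{\Re\zeta\ge0\}$, of total mass $B_\ve$, such that
\[
\E[\Psi(Y^\ve_\gamma)]-\E[\Psi(Y^\ve_{\tilde\gamma})]=(\gamma-\tilde\gamma)\int\Psi''\,d\nu
\]
whenever $\Psi$ is holomorphic near $\{\Re\zeta\ge0\}$ and $\Psi''$ is bounded on this set.
\end{lemma}

\begin{proof}
Let $X$ and $\tilde X$ be independent solutions of \eqref{eq:lattice} with rates $\gamma$ and $\tilde\gamma$, where $\tilde X_0=(\varphi/2,\varphi/2)$. Then $\zeta(X_t,\tilde X_0)=Y^\ve_\gamma$. Set $f(s,s')=\E[\Psi(\zeta(X_s,\tilde X_{s'}))]$. The operator $\Delta_\ve$ is bounded and the total masses have all moments, so $f$ is continuously differentiable by It\^o's formula. Since $\Delta_\ve$ is symmetric, it contributes equally to both partial derivatives. Differentiating $s\mapsto f(s,t-s)$ and using \eqref{eq:ito}, we obtain
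\[
f(t,0)-f(0,t)=4(\gamma-\tilde\gamma)\int_0^t\E\Big[\Psi''\big(\zeta(X_s,\tilde X_{t-s})\big)\int X^1_sX^2_s\tilde X^1_{t-s}\tilde X^2_{t-s}\,dy\Big]ds .
\]
The right-hand side defines $\nu$. Its mass is $B_\ve$, because $\E[X^1_s(y)X^2_s(y)]=z_0(s,y)$ and $\E[\tilde X^1_{t-s}\tilde X^2_{t-s}]=(S_{t-s}\varphi)^2/4$. The quantity $f(0,t)$ does not depend on $\gamma$. The same identity with $\gamma=\tilde\gamma$ shows that it equals $\E[\Psi(Y^\ve_{\tilde\gamma})]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lattice}]
Let $m>m_0:=\sup_\ve|X^\ve_0|$ and let $\tau$ be as in Lemma~\ref{L:master}. By Doob's inequality, $\P(\tau\le t)\le m_0/m$. Stopping \eqref{eq:mild} at $\tau$, we get for every $k>0$
\begin{equation}\label{eq:trunc}
\E\big[(Y^\ve_\gamma-y_0^\ve)^2\wedge k\big]\le2\,\E\int_{[0,t\wedge\tau]\times\R^d}\big(S_{t-s}\varphi(y)\big)^2\Lambda^\ve(ds,dy)+\frac{km_0}m .
\end{equation}
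Put $I_\ve=\int_0^1\!\int p_h(x)^2dx\,dh=\int_0^1p_{2h}(0)\,dh$. By \eqref{eq:bessel}, $I_\ve\ge\ve^{2-d}/C$ if $d\ge3$, and $I_\ve\sim\log(\ve^{-2})/(4\pi\sigma^2)$ if $d=2$.

\textit{Part (i).} Apply \eqref{eq:master} with $r=0$ and $\chi=\1_{[0,t+1]\times\R^d}$. This gives
\[
I_\ve\,\E\big[\Lambda^\ve([0,t\wedge\tau]\times\R^d)\big]\le C\log(2/\ve),
\]
where $C$ depends on $m$ but not on the rate. The first term on the right of \eqref{eq:trunc} therefore tends to zero. Letting $m\to\infty$ proves (i).

\textit{Part (ii), convergence.} Lemma~\ref{L:comp} with $\Psi(\zeta)=e^{-\lambda\zeta}$, $\lambda\geq0$, shows that the Laplace transform of $Y^\ve_\gamma$ at $\lambda$ is Lipschitz in $\gamma$, uniformly in $\ve$. For fixed $\gamma$ these variables are bounded in $L^2$. A diagonal argument over rational $\gamma$ thus gives a subsequence that works for all $\gamma$. Moreover $\E[Y_\gamma]=y_0$ and $\E[Y_\gamma^2]<\infty$.

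\textit{Part (ii), comparison.} For $\eta>0$ let
\[
\Psi_\eta(\zeta)=\eta^{-2}\big((1+\eta\zeta)\log(1+\eta\zeta)-\eta\zeta\big),\qquad\Psi_\eta''(\zeta)=\frac1{1+\eta\zeta}.
\]
Then $0\le\Re\Psi_\eta''\le1$ on $\{\Re\zeta\ge0\}$. Take real parts in Lemma~\ref{L:comp}. Since $\Psi_\eta(y)=o(y^2)$ as $y\to\infty$, we may let $\ve\to0$ and obtain
\[
0\le\E[\Psi_\eta(Y_\gamma)]-\E[\Psi_\eta(Y_{\tilde\gamma})]\le(\gamma-\tilde\gamma)B,\qquad\tilde\gamma\le\gamma .
\]
As $\eta\downarrow0$, $\Psi_\eta(y)$ increases to $y^2/2$ for $y\ge0$. This proves $0\le g(\gamma)-g(\tilde\gamma)\le\gamma-\tilde\gamma$.

\textit{Part (ii), small rates.} For small $\ve$ we have $\varphi\le Cp_1$ on the lattice, so $Y^\ve_\gamma\le CS_1a_t(0)$. If $\gamma<\gamma_{1/2}$, this is bounded in $L^3$ by Lemma~\ref{L:third}. The variances then converge and $g(\gamma)=\gamma$. The endpoint $\gamma_{1/2}$ follows from the continuity of $g$.

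\textit{Part (ii), upper bound.} Consider the probability measures $I_\ve^{-1}p_h(x)^2\1_{h\le1}\,dx\,dh$. Fix $\delta>0$. Since $p_h\le C/h$ and $\int_{|x|>\delta}p_h\,dx\le Ch/\delta^2$, they give mass $O(1/I_\ve)$ to $\{h>\delta\}\cup\{|x|>\delta\}$. So they converge to the unit mass at the origin.

Let $\chi\ge0$ be bounded and uniformly continuous on $\R_+\times\R^2$, and let it vanish for large times. The inner integral in \eqref{eq:master} with $r=0$ is then at least $I_\ve(\chi(s,y)-o(1))$, uniformly in $(s,y)$. For fixed $\gamma$ and $T$, $\E[\Lambda^\ve_T(\R^2)]$ is bounded in $\ve$. Dividing \eqref{eq:master} by $I_\ve$ and using $p_0(0)=\ve^{-2}$, we get
\[
\limsup_{\ve\to0}\E\int_{[0,\tau]\times\R^2}\chi\,d\Lambda^\ve\le16\sigma^2\iint\chi\,z_0\,dy\,ds .
\]
Let $\chi$ decrease to the continuum function $(S_{t-s}\varphi(y))^2\1_{s\le t}$, which is the uniform limit of its lattice analogues. Then \eqref{eq:trunc} gives
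\[
\E\big[(Y_\gamma-y_0)^2\wedge k\big]\le32\sigma^2B+km_0/m .
\]
Sending first $m$ and then $k$ to infinity yields $g(\gamma)\le16\sigma^2$.
\end{proof}

\section{Application: Hyper-rough Volterra equations with a common clock}\label{S:volterra}

The obstruction of Theorem~\ref{T:clock} is also present when there is no space variable. Let $K:(0,\infty)\to(0,\infty)$ be continuous and non-increasing, with $\int_0^1K<\infty$ and $\int_0^1K^2=\infty$. Let $g_1,g_2:\R_+\to\R_+$ be continuous. Consider
\begin{equation}\label{eq:volterra}
X^j_t=\int_0^tg_j(s)\,ds+\int_0^tK(t-s)M^j_s\,ds,\qquad j=1,2,
\end{equation}
where $M^1,M^2$ are orthogonal continuous square-integrable martingales, started at zero, with $[M^1]=[M^2]=\Lambda$.

\begin{theorem}\label{T:volterra}
Assume that $X^1$ and $X^2$ are non-decreasing and that
\[
\kappa_K=\frac4\pi\liminf_{r\downarrow0}\frac{\log K(r)}{\int_r^1K(h)^2dh}<\infty .
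\]
Then $\E[\Lambda(dt)]\le\kappa_K\,g_1(t)g_2(t)\,dt$.
\end{theorem}

\begin{proof}
For $s<t$, let $U^j_s(t)=g_j(t)+\int_0^sK(t-u)\,dM^j_u$. Integration by parts shows that $U^j$ is jointly continuous and that
\[
|U^j_s(t)-g_j(t)|\le2K(t-s)\sup_{u\le s}|M^j_u| .
\]
By the stochastic Fubini theorem, $\int_t^{t'}U^j_s(u)\,du=\E[X^j_{t'}-X^j_t\,|\,\Fc_s]\geq0$ for $s<t<t'$. Hence $U^j\ge0$.

Let $\chi\geq0$ be continuous with compact support in $(0,\infty)$, and let $\tau$ be the first time at which $|M^1|+|M^2|$ reaches $m$. For $t$ in the support of $\chi$ and small $r$, Lemma~\ref{L:quadrant} applies to $U^1_\cdot(t)$ and $U^2_\cdot(t)$ stopped at $(t-r)\wedge\tau$, with $R=C+4mK(r)$. Integrating against $\chi(t)\,dt$ gives
\[
\E\int_0^\tau\!\!\int_r^\infty K(h)^2\chi(s+h)\,dh\,\Lambda(ds)\le\frac4\pi\log(eR)\int\chi g_1g_2\,dt+C .
\]
Divide by $\int_r^1K^2$ and let $r\downarrow0$ along a sequence realizing the lower limit. As in Section~\ref{S:non}, Fatou's lemma and $m\to\infty$ conclude the proof.
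\end{proof}

\begin{example}
Let $K(t)=t^{H-1/2}/\Gamma(H+1/2)$. By \citet{AJ21}, a single equation of the form \eqref{eq:volterra}, with constant $g>0$ and its own clock $[M]=cX$, has a non-decreasing solution for all $H\in(-1/2,1/2]$ and $c>0$. Two orthogonal factors that share a clock behave differently. For $H<0$ we have $\kappa_K=0$, so the only non-decreasing solution of \eqref{eq:volterra} is the deterministic one. For $H=0$ we have $\kappa_K=2$. These two cases are the counterparts of $d\ge3$ and $d=2$.
\end{example}

\end{document}
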